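# Global stability of Minkowski space with a radiation fluid

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an open set of asymptotically flat initial data for the Einstein–Euler system with the radiation equation of state whose developments are free of shocks and causally geodesically complete, to the future and to the past. No symmetry or irrotationality is assumed. The density is small and everywhere positive, and the fluid can be modelled on any flow that is smooth on the conformal compactification of Minkowski space.

## 1. Introduction

The Einstein–Euler system governs a self-gravitating perfect fluid. Its unknowns are a Lorentzian metric $g$, an energy density $\rho>0$ and a future-directed unit timelike velocity $u$. For a radiation fluid the pressure is $\rho/3$. With zero cosmological constant the equations are

$$\mathrm{Ric}(g)-\tfrac12R(g)g=T,\qquad \operatorname{div}_gT=0,\qquad T=\tfrac43\rho\,u\otimes u+\tfrac13\rho\,g.\tag{1.1}$$

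Initial data on $\mathbb R^3$ consist of a metric $\mathring g$, a second fundamental form $k$, a density $\mathring\rho$ and the tangential part $\mathring v$ of $u$. They satisfy the constraints

$$\begin{aligned}R(\mathring g)-|k|^2+(\operatorname{tr}k)^2&=2E,& E&=\mathring\rho\,(1+\tfrac43|\mathring v|^2),\\ \operatorname{div}k-d\operatorname{tr}k&=J,& J&=\tfrac43\mathring\rho\,(1+|\mathring v|^2)^{1/2}\,\mathring v^\flat .\end{aligned}\tag{1.2}$$

Minkowski space is stable in vacuum [7, 19] and for many matter models, including massless Vlasov matter [2, 27]. See [17, 24] for recent developments. A perfect fluid is different because it forms shocks, even from small perturbations of a constant state on a flat background [6].

For asymptotically flat solutions of the Einstein–Euler system, the Cauchy theory of [3, 21] is local in time. To our knowledge, the literature contains no open set of asymptotically flat Einstein–Euler data with complete developments. We construct one.

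**Theorem 1.1 (Main result, informal statement).** *There is an open set of asymptotically flat data for (1.1), with small and everywhere positive density, whose maximal developments are smooth and causally geodesically complete in both time directions. The metric tends to the Minkowski metric, and $\rho$ is comparable to $\delta\langle t+r\rangle^{-4}\langle t-r\rangle^{-4}$ for a small constant $\delta$.*

The formal statement is Theorem 2.3.

**Remark 1.2.** The sound speed is $1/\sqrt3$ everywhere, so the pressure never becomes negligible. The fluid arrives from past null infinity, rebounds, and leaves through future null infinity.

**Remark 1.3.** The proof uses the conformal invariance of the fluid equations. We make no claim for other equations of state.

We treat gravity as a perturbation of a globally expanding Euler flow of small density. Hadžić and Jang [11] used this strategy for the Newtonian Euler–Poisson system. Our reference flows come from the Einstein cylinder, as in the conformal method of [5]. The conformal invariance of radiation fluids was used to prove stability on expanding backgrounds by Speck [25] and, with a positive cosmological constant, by Lübbe and Valiente Kroon [20]. Other global results for relativistic fluids concern cosmological spacetimes [1, 9, 22] or a fixed flat metric [8].

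The new difficulty lies at null infinity, where the Lorentz factor of the fluid grows like $r$. In its rest frame the fluid sees one metric component amplified by $r^2$, while $T$ decays only like $r^{-2}$. We handle this coupling in two steps.

- We estimate high derivatives of the metric in a frame boosted by a Lorentz factor of order $r^{1/2}$. In this frame the coupled estimate closes, with a polynomial growth rate that does not depend on the number of derivatives.
- We transport the fluid frame by the square root of $\eta^{-1}g$, where $\eta$ is the Minkowski metric. The amplified component then enters only through integrable terms.

The boosted frame is a global version of the edge-b structure used by Hintz [12] in vacuum. Wave gauges adapted to the Schwarzschild light cones appear in [13, 15, 18]. The pointwise argument uses the gauge condition and the weak null structure as in Lindblad and Rodnianski [19]. Playing growing high norms against decaying low norms is classical [16].

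**Plan of the paper.** Section 2 introduces the reference flows and the frames, and states the theorem. Section 3 contains the estimates and the proof. Appendix A treats local well-posedness, and Appendix B constructs initial data.

## 2. Motivation and a precise statement of the main theorem

### 2.1 Conformal symmetry and the reference flows

Following [23], use the unknown $\beta=\rho^{-1/4}u$, and write $|\beta|^2=-g(\beta,\beta)$. Then

$$T^{ab}=\tfrac43|\beta|^{-6}\beta^a\beta^b+\tfrac13|\beta|^{-4}g^{ab},$$

and the Euler equations read

$$A^{abc}(\beta)\nabla_a\beta_c=0,\qquad A^{abc}=8|\beta|^{-8}\beta^a\beta^b\beta^c+\tfrac43|\beta|^{-6}(g^{ab}\beta^c+g^{bc}\beta^a+g^{ca}\beta^b).\tag{2.1}$$

The tensor $A$ is symmetric and trace-free. If $|\beta|=1$, then in the rest frame of $\beta$

$$A^{abc}\zeta_a\phi_b\phi_c=\tfrac43\Big(3\zeta_0\phi_0^2+2\phi_0\sum_i\zeta_i\phi_i+\zeta_0\sum_i\phi_i^2\Big).$$

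Hence *$A^{abc}\zeta_a$ is positive definite for every causal covector $\zeta$ with $\zeta(\beta)>0$*, null covectors included.

Equation (2.1) has two symmetries. Replacing $g$ by $\Omega^2g$ with $\beta$ fixed multiplies the trace-free tensor $T^{ab}$ by $\Omega^{-6}$, and so preserves (2.1). Replacing $\beta$ by $\delta^{-1/4}\beta$ multiplies $T$ by $\delta$. Thus small $\delta$ weakens gravity without changing the fluid dynamics.

On Minkowski space set

$$r=|x|,\quad \omega=x/r,\quad q_\pm=t\pm r,\quad \tau_\pm=\langle q_\pm\rangle=(1+q_\pm^2)^{1/2},\quad U_\pm=\arctan q_\pm .$$

With $\Omega=2/(\tau_+\tau_-)$, $\tilde t=U_++U_-$ and $\tilde r=U_+-U_-$, we have

$$\Omega^2\eta=-d\tilde t^2+d\tilde r^2+\sin^2\tilde r\,d\omega^2.$$

This embeds Minkowski space in $\mathbb R\times\mathbb S^3$ with compact closure $\overline{\mathbb M}$. The point $\tilde t=\pi$, $\tilde r=0$ is denoted $i^+$.

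**Definition 2.1.** A solution $\bar\beta=\bar\rho^{-1/4}\bar u$ of (2.1) on Minkowski space is a *reference flow* if it extends to a smooth timelike vector field near $\overline{\mathbb M}$.

Since $A$ is symmetric and trace-free, every future timelike Killing field of the cylinder is a reference flow. This includes rigidly rotating flows. The basic example is $\bar\beta=\partial_{\tilde t}$, known as the conformal soliton flow [10]:

$$\bar\rho=\frac{16}{\tau_+^4\tau_-^4},\qquad \bar u=\frac{(1+t^2+r^2)\partial_t+2tr\,\partial_r}{\tau_+\tau_-}.\tag{2.2}$$

### 2.2 Notation and frames

On $M=\{t\ge0\}$ use coordinates $(s,y)\in[0,\infty)\times\mathbb R^3$, with $y=z\omega$ and

$$t=\sinh s\cosh z,\qquad r=\cosh s\sinh z.$$

Let $L=\partial_t+\partial_r$, $\underline L=\partial_t-\partial_r$, $D_i=\partial_i-\omega_i\partial_r$ and $R_{ij}=x_i\partial_j-x_j\partial_i$. Then $\tau_\pm=\cosh(s\pm z)$ and

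$$\partial_s+\partial_z=\tau_+L,\qquad \partial_s-\partial_z=\tau_-\underline L.\tag{2.3}$$

We use the smooth functions

$$\tau=\cosh s\cosh z\sim\tau_+,\qquad \ell=(\tau_+\tau_-)^{1/2},\qquad \xi=\frac{\ell^2}{\tau^2}=1-\tanh^2s\tanh^2z .$$

Note that $\xi\sim\tau_-/\tau\sim e^{-2\min(s,z)}$.

**Norms.** The metric $g_b=ds^2+dz^2+\tanh^2z\,d\omega^2$ has bounded geometry. Let $\mathcal S$ and $\mathcal B$ be the functions and vector fields that are bounded, with all covariant derivatives, for $g_b$. The first derivatives of $\log\tau$, $\log\ell$ and $\log\xi$ lie in $\mathcal S$.

The letter $V$ denotes members of a fixed $g_b$-orthonormal frame in $\mathcal B$. On $\{z\ge1\}$ we may equivalently use $\partial_s,\partial_z,R_{ij}$. For a weight $W>0$ with $\log W$ Lipschitz, put

$$|\phi|_k=\sum_{|I|\le k}|V^I\phi|,\qquad \|\phi\|_{k,W,\mathcal D}^2=\int_{\mathcal D}W^2|\phi|_k^2\,d\mathrm{vol}_{g_b}.$$

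If $\mathcal D$ is omitted, it is the slab $\{0\le s\le S\}$. All our domains are unions of cells of unit size. Summing over cells gives, uniformly in $S$, the Sobolev inequality $W|\phi|_{k-3}\lesssim\|\phi\|_{k,W}$, the Moser inequality

$$\|V^i\phi\,V^j\psi\|_{0,W}\lesssim\sup|\phi|\,\|\psi\|_{i+j,W}+\sup|\psi|\,\|\phi\|_{i+j,W},$$

and its usual version for compositions. When $\phi$ appears differentiated, we can subtract its mean on each cell and replace $\|\phi\|_{k,W}$ by $\|V\phi\|_{k-1,W}$.

The letter $\Phi$ denotes a smooth function of the listed small arguments that is uniformly of class $\mathcal S$ in $(s,y)$.

**Frames.** Let $e_a$ be obtained from $\partial_a$ by the pure boost with velocity $\tanh s\tanh z\,\omega$. Its Lorentz factor is $\xi^{-1/2}$, so the boost and its inverse have entries in $\xi^{-1/2}\mathcal S$. Set $X_a=\ell e_a$, that is,

$$X_0=\partial_s,\qquad X_i=\omega_i\partial_z+\ell D_i .$$

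Let $\mathcal E$ be the $\mathcal S$-span of the $X_a$, and write $X^{\le1}\phi=(\phi,X_a\phi)$. The letter $Z$ denotes the translations, rotations, boosts and the scaling field of Minkowski space.

Let $K_0=\partial_{\tilde t}$, and let $K_1,K_2,K_3$ be a left-invariant orthonormal frame of $\mathbb S^3$. These are Killing fields of the cylinder with constant structure coefficients. The dual coframe is $\theta^a$.

For a symmetric 2-tensor $H$ we use three arrays:

- $H^c$, its Cartesian components;
- $H^e$, its components in the frame $e_a$;
- $H^b$, the components of the endomorphism $\eta^{-1}H$ in the frame $V$.

Give $L,D_i,\underline L$ the *weights* $1,0,-1$. The components of positive weight and of weight zero are

$$H^{(+)}=\big(H(L,L),H(L,D_i)\big),\qquad H^{(0)}=\big(H(L,\underline L),H(D_i,D_j)\big).$$

**Lemma 2.2.**

*(a) The fields $Z$ generate $\mathcal B$ over $\mathcal S$. We have $\xi^{1/2}\mathcal B\subset\mathcal E\subset\mathcal B$ and $[Z,\mathcal E]\subset\mathcal E$. The flat derivatives $\nabla_{X_a}e_b$ have $e$-components in $\mathcal S$.*

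*(b) For every $k$,*
$$|H^e|_k\lesssim|H^b|_k\lesssim\xi^{-1/2}|H^e|_k .$$
*On $\{z\ge1\}$ we also have $|H^b|_k\lesssim|H^c|_k+\xi^{-1}|H^{(+)}|_k$. On $\{z\le z_0\}$ the three arrays have comparable norms.*

*(c) On $\{z\le z_0\}$ the fields $\tau^{-1}K_a$ form a basis of $\mathcal B$. On $\{z\ge1\}$,*
$$2\tau_+^{-1}K_a\in\zeta_a(\partial_s+\partial_z)+\xi\mathcal B,\tag{2.4}$$
*where $\zeta_a=K_aU_+$ is a null covector with $\zeta_0=\frac12$. On all of $M$, the $V$-components of $\xi\tau\,\theta^a$ and of $\ell^{-2}K_a\wedge K_b$ lie in $\mathcal S$.*

*(d) Let $F$ be smooth near $\overline{\mathbb M}$. Then $F\in\mathcal S$, and $F-F(i^+)\in\tau^{-1}\mathcal S$ on $\{z\le z_0\}$. On $\{z\ge1\}$ we have $\zeta_a\in\mathcal S$, and $(\partial_s+\partial_z)F$ and $(\partial_s+\partial_z)\zeta_a$ lie in $\xi\mathcal S$.*

*Bounds on $\{z\le z_0\}$ depend on $z_0$.*

*Proof. The region $z\le z_0$.* As $s_0\to\infty$, the maps $(s-s_0,y)\mapsto e^{-s_0}(t,x)$ converge smoothly to a diffeomorphism. So $\tau\partial_\mu$ is a basis of $\mathcal B$. Since $\xi\sim1$, we have $\mathcal E=\mathcal B$.

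The translations generate $\mathcal B$ for bounded $s$. For large $s$ use

$$(t^2-r^2)\partial_t=t(t\partial_t+r\partial_r)-x^i(t\partial_i+x_i\partial_t),\qquad t\partial_i=(t\partial_i+x_i\partial_t)-x_i\partial_t .$$

The $K_a$ are conformal Killing fields of $\eta$, so their coefficients are polynomials of degree at most two. Also $\theta^a=\pm\Omega^2\eta(K_a,\cdot)$ and $\Omega\sim\tau^{-2}$. This proves (a)–(c) in this region. For (d), write $VF$ as a combination of the $\tau^{-1}K_aF$, iterate, and integrate in $s$ from infinity.

*The region $z\ge1$.* Here $r\sim\tau$, so $\mathcal E$ is generated by $\partial_s$, $\partial_z$ and $\xi^{1/2}R_{ij}$. By (2.3) and the identities

$$q_+L,\ q_-\underline L=(t\partial_t+r\partial_r)\pm\omega^i(t\partial_i+x_i\partial_t),$$

the $Z$ belong to $\mathcal B$ and generate it. The angular part of each $Z$ is a vector field on $\mathbb S^2$ times $1$, $1/r$ or $t/r=\tanh s\coth z$. The $s$- and $z$-derivatives of these factors lie in $\xi\mathcal S$. This gives $[Z,\mathcal E]\subset\mathcal E$.

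Next,

$$e_0+\omega_ie_i=(\tau_+/\ell)L,\qquad e_0-\omega_ie_i=(\tau_-/\ell)\underline L,$$

and the angular part of $e_i$ is $D_i$. The fields $L,\underline L,D_i$ are parallel along $\partial_s$ and $\partial_z$. Their derivatives along $\ell D_j$ have Cartesian components in $(\ell/r)\mathcal S=\xi^{1/2}\mathcal S$, hence $e$-components in $\mathcal S$. This completes (a).

Up to combinations with coefficients in $\mathcal S$, the arrays in (b) are

$$\begin{aligned}H^e&:\quad \xi^{-1}H_{LL},\ \ \xi^{-1/2}H_{LD},\ \ H^{(0)},\ \ \xi^{1/2}H_{\underline LD},\ \ \xi H_{\underline L\underline L},\\ H^b&:\quad \xi^{-1}H_{LL},\ \ \xi^{-1}H_{LD},\ \ H^{(0)},\ \ H_{\underline LD},\ \ \xi H_{\underline L\underline L}.\end{aligned}$$

The second line comes from writing $\eta^{-1}H$ in the frame $\tau_+L,\tau_-\underline L,rD_i$. This proves (b).

Finally, $\partial_{U_\pm}=\frac12\tau_\pm(\partial_s\pm\partial_z)$ and $\sin\tilde r=2r/\ell^2\sim\tau_-^{-1}$. Each $K_a$ is a combination of $\partial_{U_+}$, $\partial_{U_-}$ and $R_{ij}/\sin\tilde r$, with coefficients smooth in $(\tilde r,\omega)\in[0,\pi]\times\mathbb S^2$. The dual statement holds for $\theta^a$. We have $U_\pm\in\mathcal S$, $(\partial_s+\partial_z)U_+=2/\tau_+$ and $(\partial_s+\partial_z)U_-=0$. This gives (2.4), the bound on $\theta^a$, and (d). The bound on $K_a\wedge K_b$ holds because the leading terms in (2.4) are parallel. ∎

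### 2.3 Formulation of the stability problem

Fix $0<\gamma\le\frac12$ and $0<\kappa\le\gamma/100$. Let $|m|\le\varepsilon$ and $0<\delta\le\varepsilon$.

**The metric.** Take a cutoff $\psi(z)$ equal to $0$ for $z\le1$ and to $1$ for $z\ge2$. Set

$$g_0=\eta+m\psi(z)\Big(\frac2r(dt^2-dr^2)-4r\log r\,d\omega^2\Big).$$

The tensor in parentheses is the $m$-derivative at $m=0$ of the Schwarzschild metric in the tortoise coordinate. It therefore solves the linearized vacuum equations, and

$$\begin{gathered}(g_0-\eta)^{(+)}=0,\qquad|\partial^j(g_0-\eta)|\lesssim\varepsilon\tau^{-1-j}\log2\tau,\\ |\partial^j\mathrm{Ric}(g_0)|\lesssim\varepsilon\tau^{-3-j}\log(2\tau)\mathbf 1_{z\le2}+\varepsilon^2\tau^{-4-j}\log^2 2\tau .\end{gathered}\tag{2.5}$$

Write $g=\eta+H=g_0+h$. We impose the gauge condition

$$g^{\alpha\beta}\Gamma^\mu_{\alpha\beta}(g)=f^\mu:=g_0^{\alpha\beta}\Gamma^\mu_{\alpha\beta}(g_0).\tag{2.6}$$

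Since $T$ is trace-free, the Einstein equations reduce to

$$g^{\alpha\beta}\partial_\alpha\partial_\beta H=Q(g;\partial H,\partial H)+\mathcal L_fg-2T.\tag{2.7}$$

Here $Q_{\mu\nu}$ is a sum of contractions of $\partial H\otimes\partial H$ with two copies of $g^{-1}$. We need no other property of $Q$.

Subtracting the corresponding identity for $g_0$, with $\Box=-\partial_t^2+\Delta$, gives

$$\Box h=-(g^{\alpha\beta}-\eta^{\alpha\beta})\partial_\alpha\partial_\beta h+Q(\eta;\partial h,\partial h)+\mathcal R-2T+2\mathrm{Ric}(g_0),\tag{2.8}$$

$$|\mathcal R^c|\lesssim|H^c||\partial h^c|^2+\varepsilon\tau^{-2+\kappa}|\partial h^c|+\varepsilon\tau^{-3+\kappa}|h^c| .$$

In the same way (2.6) becomes

$$\partial^\alpha h_{\alpha\nu}-\tfrac12\partial_\nu\operatorname{tr}_\eta h=\Phi(H^c)\,H\,\partial h+\Phi(H^c,h^c)\,h\,\partial g_0 .\tag{2.9}$$

**The fluid.** Define $\Lambda=(1+\eta^{-1}H)^{-1/2}$ by its power series. Since $\eta^{-1}H$ is self-adjoint for $\eta$, we have $g(\Lambda\cdot,\Lambda\cdot)=\eta$. So $E_a=\Lambda K_a$ is orthonormal for $\Omega^2g$.

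Write $\bar\beta=\bar\beta^aK_a$, and define the perturbation $w$ by

$$\beta=\delta^{-1/4}(\bar\beta^a+w^a)E_a .\tag{2.10}$$

We regard $w=(w_c)$ as a column vector. Let $\mathcal A^a$ be the symmetric matrix $A^{abc}(\bar\beta+w)$, computed with the constant metric $\operatorname{diag}(-1,1,1,1)$.

Write (2.1) for $\Omega^2g$ in the frame $E_a$, and subtract the equation for $\bar\beta$. The result is

$$\mathcal A^aE_aw=F_0w+\tau F_1,\qquad F_1=\Phi(w,H^b)\cdot(H^b,VH^b).\tag{2.11}$$

Here $F_0$ is a smooth function of $w$ and of the point of $\overline{\mathbb M}$, and $F_1$ is linear in the pair $(H^b,VH^b)$.

The form of $F_1$ is essential, so we verify it. The term $\tau F_1$ collects $\mathcal A^a((\Lambda-1)K_a)\bar\beta$ and the change in the connection coefficients. The first has the stated form because $K_a\in\tau\mathcal B$. The connection coefficients are constant linear combinations of the structure coefficients

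$$-d(\theta^c\circ\Lambda^{-1})(\Lambda K_a,\Lambda K_b).$$

By Lemma 2.2(c), the 2-form here has size $(\xi\tau)^{-1}$ and the bivector has size $\ell^2$. Their product has size $\tau$. The expression is affine in $V\Lambda$, and reduces to its background value when $H^b$ and $VH^b$ vanish.

By (2.4), the $e$-components of $\Omega K_a$ lie in $\xi^{-1/2}\mathcal S$. Since $\Omega=2\ell^{-2}$,

$$\rho=\delta\Omega^4|\bar\beta+w|^{-4},\qquad T^e=\delta\ell^{-8}\xi^{-1}\Phi(H^e,w).\tag{2.12}$$

In particular,

$$\ell^2T^e=\delta\xi\,\Phi(H^e,w),\qquad|T^c|\lesssim\delta\tau^{-2}\tau_-^{-6},\qquad|T^{(0)}|\lesssim\delta\tau^{-3}.\tag{2.13}$$

### 2.4 Main result

Let $e$ be the Euclidean metric, and let $\bar v$ be the spatial part of $\bar u$. In (2.14), $\bar\rho$ and $\bar v$ are evaluated at $t=0$.

**Theorem 2.3.** *Let $\bar\beta$ be a reference flow, $0<\gamma\le\frac12$ and $0<\kappa\le\gamma/100$. There exist $N\in\mathbb N$ and $\varepsilon_0,C>0$ with the following property. Let $0<\delta\le\varepsilon\le\varepsilon_0$ and $|m|\le\varepsilon$. Let $(\mathring g,k,\mathring\rho,\mathring v)$ be a smooth solution of (1.2) such that, for $|\alpha|\le N+1$,*

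$$\begin{aligned}\langle r\rangle^{1+\gamma}\Big|\partial^\alpha\Big(\mathring g-\big(1+\tfrac{2m}{\langle r\rangle}\big)e\Big)\Big|+\langle r\rangle^{2+\gamma}|\partial^\alpha k|\qquad&\\ +\Big|\partial^\alpha\Big(\frac{\mathring\rho}{\delta\bar\rho}-1\Big)\Big|+|\partial^\alpha(\mathring v-\bar v)|&\le\varepsilon\langle r\rangle^{-|\alpha|}.\end{aligned}\tag{2.14}$$

*Then the maximal globally hyperbolic development is smooth, and it is future and past causally geodesically complete. The future of the initial hypersurface is covered by coordinates $(t,x)\in M$ in which*

$$|(g-\eta)^c|\le C\varepsilon\tau^{-1+\kappa},\qquad\Big|\frac{\rho}{\delta\bar\rho}-1\Big|+|w|_1\le C\varepsilon .\tag{2.15}$$

*Along every outgoing ray $\{q_-,\omega\text{ constant}\}$, $r^4\rho$ has a positive limit. The corresponding statements hold in the past.*

**Remark 2.4.** The reference flow need not be close to (2.2), and the relative perturbation of the fluid need not decay at spatial infinity. Appendix B constructs data satisfying (2.14).

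**A priori assumptions.** Let $\varepsilon_1=\varepsilon^{3/4}$. Define the weight $\mu=\tau_-^{-\gamma}$ for $q_-\le0$ and $\mu=1$ for $q_-\ge0$. We consider the solution of (2.7), (2.11) given by Proposition A.1 on a slab $0\le s\le S$, and assume that

$$|H^b|_2+|w|_1\le\varepsilon_1,\qquad|h^c|\le\varepsilon_1\tau^{-1+\kappa}\mu .\tag{2.16}$$

Constants are chosen in the order $p,N,z_*,s_*,\varepsilon_0$, and we take $S\ge s_*+1$. Implicit constants never depend on $S,\varepsilon,\delta,m$.

## 3. Energy estimates and proof of the main theorem

We begin with a linear estimate for $P=\ell^2g^{\alpha\beta}\partial_\alpha\partial_\beta$, acting on the Cartesian components of 2-tensors. Let $G^{ab}$ be the inverse of the matrix $g(e_a,e_b)$.

**Lemma 3.1.** *There is an absolute constant $p\ge1$ such that, with $W_*=e^{-ps-z}$,*

$$\|X^{\le1}\phi^e\|_{0,W_*}\lesssim\|e^{-z}X^{\le1}\phi^e\|_{L^2(\{s=0\})}+\|(P\phi)^e\|_{0,W_*}$$

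*for every smooth $\phi$ with $X^{\le1}\phi^e$ uniformly locally square integrable on slices.*

*Proof.* By Lemma 2.2(a), $(P\phi)^e=G^{ab}X_aX_b\phi^e+O(|X^{\le1}\phi^e|)$. Also $[X_a,X_b]\in\mathcal E$, and the $X_a$ have bounded divergence. By (2.16), $|G-\eta|_1\lesssim\varepsilon_1$. Multiplying by $e^{-2z}\partial_s\phi^e$ and integrating over a slice shows that

$$\mathsf E(s)=\int e^{-2z}\big(-G^{00}|\partial_s\phi^e|^2+G^{ij}X_i\phi^e\cdot X_j\phi^e+|\phi^e|^2\big)$$

satisfies $\mathsf E'\le C_0\mathsf E+\int e^{-2z}|(P\phi)^e|^2$ with an absolute constant $C_0$. Take $2p\ge C_0+2$, multiply by $e^{-2ps}$ and integrate. ∎

We now fix $N$ so that

$$7(p+3)\le\kappa(N-3).\tag{3.1}$$

### 3.1 Fluid estimates

For large numbers $s_*\ge z_*$, define the inner and outer regions

$$\mathcal I=\{s_*\le s\le S,\ z\le z_*\},\qquad\mathcal O=\{s_*\le s\le S,\ z\ge z_*-1\}.$$

The slab $s\le s_*+1$ is controlled by Proposition A.1(ii). In the next two proofs, $C_*$ may depend on $s_*$ and $z_*$, while $C$ does not depend on $s_*$.

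The matrix $A_+=\mathcal A^a\zeta_a$ is uniformly positive definite, by Section 2.1. On $\mathcal O$, (2.4) turns (2.11) into

$$(\partial_s+\partial_z)w+B^jV_jw=\xi\,\Phi(w)w+\Phi(w,H^b)\cdot(H^b,VH^b).\tag{3.2}$$

Here the $V_j$ are $\partial_s,\partial_z,R_{ij}$. The matrices $A_+B^j$ are symmetric, and

$$B^j=\xi\,\Phi(w,H^b)+\Phi(w,H^b)H^b .$$

By Lemma 2.2(d) and (2.16),

$$|B^j|_1+|(\partial_s+\partial_z)A_+|\le C\varepsilon_2,\qquad \varepsilon_2:=e^{-2z_*}+\varepsilon_1,\tag{3.3}$$

with $C$ independent of $z_*$.

**Lemma 3.2 (Outer estimate).** *Let $z_*$ be large and $k\le N$. Suppose that $We^z$ is bounded on $\mathcal O$, that $\|W\|_{L^2(\{s=s_*\})}\lesssim1$, and that*

$$|\nabla\log W|\le p+5,\qquad(\partial_s+\partial_z)\log W\le-\kappa .$$

*Then*

$$\|w\|_{k,W,\mathcal O}\lesssim\varepsilon+\|H^b\|_{k+1,W,\mathcal O}+\|w\|_{k,W,\mathcal I\cap\mathcal O}.$$

*Proof.* Let $\chi(z)$ vanish for $z\le z_*-1$ and equal $1$ for $z\ge z_*$. Put $\phi=\chi V^Iw$ with $|I|\le k$, and $\mathcal P=\partial_s+\partial_z+B^jV_j$. The $V_j$ commute with $\partial_s+\partial_z$. So (3.2) and the Moser inequalities give

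$$\|\mathcal P\phi\|_{0,W,\mathcal O}\le C\big(\varepsilon_2\|w\|_{k,W,\mathcal O}+\|H^b\|_{k+1,W,\mathcal O}+\|w\|_{k,W,\mathcal I\cap\mathcal O}\big).$$

Integrate $W^2\langle A_+\mathcal P\phi,\phi\rangle$ by parts against $ds\,dz\,d\omega$. The flux through $s=S$ is nonnegative. The flux through $s=s_*$ is at most $C_*\varepsilon^2$. By (3.3), the bulk term is at least

$$\int W^2\big(\kappa\langle A_+\phi,\phi\rangle-C\varepsilon_2|\phi|^2\big).$$

Hence $\|\phi\|_{0,W,\mathcal O}\le C_*\varepsilon+C\|\mathcal P\phi\|_{0,W,\mathcal O}$. The constants $C$ do not depend on $z_*$. Sum over $I$, and take $z_*$ large and $\varepsilon$ small to absorb the term with $\varepsilon_2$. ∎

We fix $z_*$, taking it so large that also

$$2\tau_+^{-1}\mathcal A^aE_a(z)=A_+(1+B^z)>0\quad\text{on }\{z=z_*,\ s\ge z_*\},\tag{3.4}$$

where $B^z$ is the coefficient of $\partial_z$. Thus no sound wave enters $\mathcal I$ through its lateral boundary.

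**Lemma 3.3 (Inner estimate).** *Let $s_*$ be large, $2\le k\le N$, and $W=e^{-\lambda s}$ with $\lambda\in\{-\gamma/4,\,p\}$. Then*

$$\|Vw\|_{k-1,W,\mathcal I}\lesssim\varepsilon+\|H^b\|_{k+1,W,\mathcal I}.$$

*For $\lambda=p$ the same bound holds for $\|w\|_{k,W,\mathcal I}$.*

*Proof.* All norms are taken over $\mathcal I$ with weight $W$. Since $e^{-s}K_a$ is a basis of $\mathcal B$ there,

$$n:=\|Vw\|_{k-1}\sim\sum_{1\le|I|\le k}\|e^{-|I|s}K^Iw\|_0 .$$

We use Hardy's inequality: for $a>0$,

$$\|e^{-as}\phi\|_{L^2(s_*,S)}\le C_a\big(e^{-as_*}|\phi(s_*)|+\|e^{-as}\partial_s\phi\|_{L^2(s_*,S)}\big).\tag{3.5}$$

With $a=\lambda+1$ it gives $\|e^{-s}w\|_0\le C_*\varepsilon+Ce^{-s_*}n$.

Write $\mathcal A^aE_a=(\mathcal A^a_\infty+\tilde B^a)K_a$, where $\mathcal A^a_\infty$ is the constant matrix $A^{abc}(\bar\beta(i^+))$. By Lemma 2.2(d),

$$|\tilde B|_1\le C\varepsilon_3,\qquad \varepsilon_3:=e^{-s_*}+\varepsilon_1 .$$

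Apply $e^{-(j+1)s}K^I$ to (2.11), where $2\le j=|I|\le k$. The following terms arise.

- The commutator $[K^I,K_a]$ is a constant combination of words of length $j$. It contributes at most $Ce^{-s_*}n$.
- Terms in which $\tilde B$ is differentiated contribute at most $C(\varepsilon_3n+\|e^{-s}w\|_0+\|H^b\|_k)$. This follows from the Moser inequality, since derivatives of $\bar\beta^a$ lie in $e^{-s}\mathcal S$.
- The term $F_0w$ contributes at most $C(e^{-s_*}n+\|e^{-s}w\|_0)$.
- The term $\tau F_1$ contributes at most $C(\|H^b\|_{k+1}+\varepsilon_1n)$.

Therefore $\phi=K^Iw$ satisfies

$$\|e^{-(j+1)s}\mathcal A^aE_a\phi\|_0\le C_*\varepsilon+C\big(\varepsilon_3n+\|H^b\|_{k+1}\big).\tag{3.6}$$

Let $\sigma=\frac32-\lambda-j$, so that $\sigma\le-\frac38$. Integrate the divergence of

$$e^{2\sigma s}\langle\mathcal A^a\phi,\phi\rangle E_a$$

over $\mathcal I$, using the volume form of the cylinder. This form is comparable to $e^{-4s}d\mathrm{vol}_{g_b}$, and the $K_a$ are divergence-free for it.

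Since $ds$ is timelike, $\mathcal A^aE_a(s)\ge ce^s$. Also $|K_a\tilde B^a|\le C\varepsilon_3e^s$. The fluxes through $s=S$ and $z=z_*$ are nonnegative, the latter by (3.4). As $\sigma<0$, for small $\varepsilon_3$ we obtain

$$\int_{\mathcal I}e^{(2\sigma-3)s}|\phi|^2\,d\mathrm{vol}_{g_b}\le C_*\varepsilon^2+C\int_{\mathcal I}e^{(2\sigma-3)s}|e^{-s}\mathcal A^aE_a\phi|^2\,d\mathrm{vol}_{g_b}.$$

Because $2\sigma-3=-2\lambda-2j$, the norm $\|e^{-js}K^Iw\|_0$ is bounded by the right side of (3.6).

For $j=1$, apply (3.5) with $a=\lambda+1$ to $K_cw$, using $|\partial_sK_cw|\le Ce^{-s}\sum_{|I|=2}|K^Iw|$. Altogether,

$$n\le C_*\varepsilon+C\big(\varepsilon_3n+\|H^b\|_{k+1}\big).$$

We now fix $s_*$ large and absorb the term $C\varepsilon_3n$. The last assertion follows from (3.5) with $a=p$. ∎

### 3.2 The coupled high-order estimate

**Proposition 3.4.** *We have $\|X^{\le1}H^e\|_{N,W_*}+\|w\|_{N,\xi W_*}\lesssim\varepsilon$. In particular,*

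$$|h^c|_{N-3}\lesssim\varepsilon\tau^{p+1}.\tag{3.7}$$

*Proof.* Let $\mathcal N=\|X^{\le1}H^e\|_{N,W_*}$. It is finite by Proposition A.1.

*The fluid.* Use Lemma 3.3 with $\lambda=p$, and Lemma 3.2 with $W=e^{-2\min(s,z)}W_*\sim\xi W_*$. Lemma 2.2(b) and the inclusion $\xi^{1/2}\mathcal B\subset\mathcal E$ give

$$|H^b|_{N+1}\lesssim\xi^{-1}|X^{\le1}H^e|_N .$$

Hence

$$\|w\|_{N,\xi W_*}\lesssim\varepsilon+\|H^b\|_{N+1,\xi W_*}\lesssim\varepsilon+\mathcal N.\tag{3.8}$$

*The sources.* Multiply (2.7) by $\ell^2$ and take $e$-components.

- By covariance, the quadratic term is $\Phi(H^e)(X^{\le1}H^e)^2$. Its $\|\cdot\|_{N,W_*}$ norm is $O(\varepsilon_1\mathcal N)$.
- By (2.5), the $e$-components of $\ell f$ and $\ell^2\partial f$ lie in $\varepsilon\mathcal S$, because $\ell\xi^{-1/2}=\tau$. So $\ell^2\mathcal L_fg$ contributes $O(\varepsilon+\varepsilon\mathcal N)$.
- By (2.13), $\ell^2T$ contributes $O(\delta(1+\mathcal N+\|w\|_{N,\xi W_*}))$.

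The factor $\xi$ in (2.13) matches the weight in (3.8). We conclude that

$$\|(PH)^e\|_{N,W_*}\lesssim\varepsilon+\varepsilon_1\mathcal N .$$

*Commutation.* By Lemma 2.2(a), $\mathcal L_Z$ acts on $e$-components as $Z$ plus a matrix in $\mathcal S$. The same lemma gives

$$\sum_{|I|\le N}|X^{\le1}(\mathcal L_Z^IH)^e|\sim|X^{\le1}H^e|_N .$$

Split $P=P_0+P_1$ with $P_0=\ell^2\Box$. Since $\Box\mathcal L_Z=(\mathcal L_Z+c_Z)\Box$ for a constant $c_Z$, we have the exact identity

$$P_0\mathcal L_Z=\tilde{\mathcal L}_ZP_0,\qquad\tilde{\mathcal L}_Z=\mathcal L_Z+c_Z-Z\log\ell^2 .$$

Thus

$$P\mathcal L_Z^IH=\tilde{\mathcal L}_Z^I(PH)+\big(P_1\mathcal L_Z^I-\tilde{\mathcal L}_Z^IP_1\big)H .$$

Because $[Z,\mathcal E]\subset\mathcal E$, the last term is a sum of products

$$V^i(G-\eta)\cdot V^jX^{\le1}H^e,\qquad i,j\le N,\quad i+j\le N+1,$$

with coefficients in $\mathcal S$. By the Moser inequality and (2.16), its norm is $O(\varepsilon_1\mathcal N)$.

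Lemma 3.1 applied to $\mathcal L_Z^IH$ now gives $\mathcal N\lesssim\varepsilon+\varepsilon_1\mathcal N$. So $\mathcal N\lesssim\varepsilon$, and (3.8) bounds $w$.

Finally, (3.7) follows from the Sobolev inequality, the bounds $W_*^{-1}\lesssim\tau^p$ and $|H^c|_k\lesssim\xi^{-1}|H^e|_k\lesssim\tau|H^e|_k$, and (2.5). ∎

### 3.3 Pointwise estimates

We use repeatedly that $\partial_\mu\in(\xi\tau)^{-1}\mathcal B$, so a Cartesian derivative gains a factor $\tau_-^{-1}$. On $\{z\ge1\}$ we have $L,D_i\in\tau^{-1}\mathcal B$. On $\{z\le2\}$ we have $\tau_-\sim\tau$ and $\mu\sim1$.

**Lemma 3.5.** *Suppose that $|h^c|\le a\tau^{-1+\kappa}\mu$ with $\varepsilon\le a\le\varepsilon_1$. Then*

$$|h^c|_7\lesssim a\tau^{-1+2\kappa}\mu,\qquad|H^b|_6\lesssim a\tau^{-\gamma/2},$$

*and $|\underline Lh^{(+)}|\lesssim a\tau^{-2+4\kappa}\mu$ on $\{z\ge1\}$.*

*Proof.* The bound (3.7) exceeds the assumed bound by at most a factor $C\tau^{p+3}$. Interpolation between $C^0$ and $C^{N-3}$ on unit cells, with (3.1), gives the first estimate. It implies the second on $\{z\le1\}$.

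On $\{z\ge1\}$, contract (2.9) with $Y\in\{L,D_i\}$. The only term on the left that contains an $\underline L$-derivative is $-\frac12\underline L(h(L,Y))$. The other terms on the left are of the form $\tau^{-1}\mathcal Bh^c$. The fields $\partial_s,\partial_z,R_{ij}$ commute with $\tau_-\underline L=\partial_s-\partial_z$. We therefore get

$$|\underline LV^Ih^{(+)}|\lesssim a\tau^{-2+4\kappa}\mu,\qquad|I|\le6 .$$

Integrate along the incoming ray from $t=0$. This ray stays in $\{z\ge1\}$, and $q_+$ is constant on it. By Proposition A.1(i),

$$|h^{(+)}|_6\lesssim\varepsilon\tau^{-1-\gamma}+a\tau^{-2+4\kappa}\int_{-q_+}^{q_-}\mu\,dq\lesssim a\,\tau_-\tau^{-1-\gamma+4\kappa}.$$

Since $H^{(+)}=h^{(+)}$, Lemma 2.2(b) gives the second estimate. ∎

**Proposition 3.6 (Decay of the metric).** *We have $|h^c|\lesssim\varepsilon\tau^{-1+\kappa}\mu$ and $|H^b|_6\lesssim\varepsilon\tau^{-\gamma/2}$.*

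*Proof.* We use Lemma 3.5 with $a=\varepsilon_1$, and set

$$\mathcal G=\varepsilon_1^2\,\tau^{-2-\gamma/4}\tau_-^{-1}\mu .$$

*Step 1: the structure of (2.8).* By Lemma 2.2(a), the quasilinear term is $O(\ell^{-2}|H^e|\,|h^c|_2)=O(\mathcal G)$. Also $|\mathcal R^c|\lesssim\mathcal G$. On $\{z\le1\}$ the quadratic term is $O(\mathcal G)$ as well.

On $\{z\ge1\}$, evaluate $Q(\eta;\partial h,\partial h)$ on two members $Y,Y'$ of the null frame, and expand the contractions in that frame. In each term the weights of the six slots add up to the total weight of $Y,Y'$. This is because a contraction pairs $L$ with $\underline L$, or $D_i$ with $D_i$.

Terms containing an $L$- or $D_i$-derivative are $O(\mathcal G)$. In the remaining terms both derivatives are $\underline L$, so the weights of the two components of $h$ add up to the weight of $Y,Y'$ plus two. This number is nonnegative, which leaves two cases.

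- One component has positive weight. The term is then $O(\mathcal G)$ by Lemma 3.5.
- Both components have weight zero. This forces $Y=Y'=\underline L$.

With (2.5) and (2.13), we obtain

$$|(\Box h)^{(0)}|\lesssim\mathcal G+\varepsilon\tau^{-3+\kappa}\qquad(z\ge1),\tag{3.9}$$

$$|\Box h^c|\lesssim\mathbf 1_{z\ge1}|\underline Lh^{(0)}|^2+\varepsilon\tau^{-2+\kappa/2}\tau_-^{-1}\mu .\tag{3.10}$$

*Step 2: the components of weight zero.* In Cartesian components,

$$L\underline L(rh)=-r\Box h+r^{-1}\Delta_\omega h .$$

The null frame depends only on $\omega$. So (3.9) gives

$$|L\underline L(rh^{(0)})|\lesssim\varepsilon_1\big(\tau^{-1-\gamma/4}\tau_-^{-1}+\tau^{-2+2\kappa}\big).$$

Integrate backwards along the outgoing ray until it meets $\{s=0\}$ or $\{z=1\}$. At that point $\tau\sim\tau_-$, so $|\underline L(rh^{(0)})|\lesssim\varepsilon_1\tau_-^{-1+2\kappa}$ there. Since $q_+\ge|q_-|$ along the ray, the integral obeys the same bound. Hence

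$$|\underline Lh^{(0)}|\lesssim\varepsilon_1\tau^{-1}\tau_-^{-1+2\kappa}.$$

As $\varepsilon_1^2\le\varepsilon$, (3.10) becomes

$$|\Box h^c|\lesssim\varepsilon\tau^{-2+\kappa/2}\tau_-^{-1}\mu .$$

*Step 3: integration.* The forward fundamental solution is positive, and this majorant is radial. By the formula for radial solutions, the Duhamel part of $h^c$ is bounded by

$$\frac{C\varepsilon}r\int_{|q_-|}^{q_+}\langle q\rangle^{-1+\kappa/2}dq\int_{-\infty}^{q_-}\langle q\rangle^{-1}\mu(q)\,dq .$$

The first integral is $O(r\tau^{-1+\kappa/2})$. This is clear if $r\ge\tau_+/8$. Otherwise the interval has length at most $2r$, and $\langle q\rangle\sim\tau$ on it. The second integral is $O(\mu\log2\tau)$.

For the free part, use Kirchhoff's formula and Proposition A.1(i). The mean of $\langle\cdot\rangle^{-\nu}$ over the sphere of radius $t$ about $x$ equals

$$\frac1{2tr}\int_{|q_-|}^{q_+}q\langle q\rangle^{-\nu}dq .$$

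Taking $\nu=1+\gamma$ and $\nu=2+\gamma$ bounds the free part by $C\varepsilon\tau^{-1}\tau_-^{-\gamma}$.

This proves the first estimate. The second follows from Lemma 3.5 with $a=C\varepsilon$. ∎

**Proposition 3.7 (Boundedness of the fluid).** *We have $|w|_1\lesssim\varepsilon$. On $\mathcal O$ we also have $|(\partial_s+\partial_z)w|\lesssim\varepsilon\xi^{\gamma/4}$.*

*Proof.* Apply Lemma 3.3 with $k=5$ and $\lambda=-\gamma/4$. By Proposition 3.6,

$$\|Vw\|_{4,e^{\gamma s/4},\mathcal I}\lesssim\varepsilon .$$

So $|Vw|\lesssim\varepsilon e^{-\gamma s/4}$ on $\mathcal I$. Integrating in $s$ gives $|w|\lesssim\varepsilon$. In particular, the $H^5$ norm of $w$ on each unit cell of $\mathcal I$ is $O(\varepsilon)$.

Next apply Lemma 3.2 with $k=5$ and

$$W_q=e^{-\kappa\min(s,z)-|s-z-q|},\qquad q\in\mathbb R .$$

These weights satisfy $(\partial_s+\partial_z)\log W_q=-\kappa$, and they are bounded in $L^2(M)$ uniformly in $q$. Hence $\|w\|_{5,W_q,\mathcal O}\lesssim\varepsilon$. Choosing $q=s-z$ at a given point, the Sobolev inequality gives $|w|_2\lesssim\varepsilon\xi^{-\kappa/2}$.

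Differentiate (3.2) at most once, and use $\tau^{-1}\lesssim\xi$:

$$|(\partial_s+\partial_z)V^{\le1}w|\lesssim(\xi+|H^b|_2)|w|_2+|H^b|_2\lesssim\varepsilon\xi^{\gamma/4}.$$

The function $\xi^{\gamma/4}\sim e^{-\gamma\min(s,z)/2}$ is uniformly integrable along the lines $s-z=\text{const}$. Integrating from $\{s=s_*\}$ or $\{z=z_*\}$ completes the proof. ∎

### 3.4 Proof of the main theorem

**Global existence.** For small $\varepsilon$, Proposition A.1 shows that (2.16) holds with $\varepsilon_1/2$ in place of $\varepsilon_1$ on $[0,s_*+1]$. On any longer slab where (2.16) holds, Propositions 3.6 and 3.7 replace $\varepsilon_1$ by $C\varepsilon\le\varepsilon_1/2$. By Proposition A.1(iii), the solution therefore exists on all of $M$. By Proposition A.1(iv), it solves (1.1).

The bounds (2.15) follow from Propositions 3.6 and 3.7, (2.5) and (2.12). Along an outgoing ray, $w$ converges by Proposition 3.7 and $r\Omega\to1/\tau_-$. So $r^4\rho$ has a positive limit.

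**Completeness.** Let $c$ be a future-directed causal curve in $M$, and write $\dot c=\dot c^ae_a$. Since $H^e$ is small,

$$|\dot c^i|\le2\dot c^0=2\ell\dot s .$$

As $X_a\in\mathcal B$, this gives $|\dot c|_{g_b}\lesssim\dot s$. Causal curves therefore stay in compact sets while $s$ is bounded. In particular, $M$ is a future development of $\{s=0\}$.

Now let $c$ be a geodesic with affine parameter $\lambda\ge0$, and put $\mathcal J=\sum_Z|g(\dot c,Z)|$. Since $\partial_s$ is a bounded combination of the $Z$,

$$\ell^2\dot s\lesssim|g(\dot c,\partial_s)|\lesssim\mathcal J .$$

We have $\frac d{d\lambda}g(\dot c,Z)=\frac12(\mathcal L_Zg)(\dot c,\dot c)$. The tensor $\mathcal L_Zg$ is a constant multiple of $g$, plus a tensor with $e$-components $O(|H^e|_1)$. By Proposition 3.6,

$$|\dot{\mathcal J}|\lesssim|g(\dot c,\dot c)|+\tau^{-\gamma/2}\ell^2\dot s^2\lesssim|g(\dot c,\dot c)|+e^{-\gamma s/2}\dot s\,\mathcal J .$$

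Here $g(\dot c,\dot c)$ is constant, and $\int e^{-\gamma s/2}ds<\infty$. Gronwall's inequality gives $\dot s\lesssim\mathcal J\le C_c(1+\lambda)$, with $C_c$ depending on the geodesic. So $(c,\dot c)$ stays in a compact set on bounded $\lambda$-intervals, and $c$ is future complete.

**The past.** Time reversal takes reference flows to reference flows and preserves the form of (2.14). The same argument therefore gives a complete past development. By local geometric uniqueness [4], the two halves join smoothly into a globally hyperbolic development. It is causally geodesically complete, so it has no proper smooth extension. Hence it is the maximal development. ∎

## Appendix A. Local-in-time well-posedness

We use the standard theorem on quasilinear symmetric hyperbolic systems in three space dimensions ([14], [26, Chapter 16]). For $N>5/2$, $H^N$ data have a unique local solution. It satisfies the usual $H^N$ energy estimates and retains any higher regularity. It continues as long as its $C^1$ norm is bounded and its values stay in a compact subset of the region of hyperbolicity. By finite speed of propagation, the theorem also holds in uniformly local spaces.

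**Proposition A.1.** *Assume (2.14). After a change of coordinates on $\mathbb R^3$, the data determine Cauchy data for (2.7), (2.11) with the following properties.*

*(i) On $\{s=0\}$ we have $|h^c|_7\lesssim\varepsilon\langle r\rangle^{-1-\gamma}$.*

*(ii) Given $S_0$, a smooth solution exists for $0\le s\le S_0$ if $\varepsilon$ is small. For $|I|\le N$, the $L^2$ norms of $V^I(X^{\le1}H^e,w)$ on unit balls of the slices are at most $C(S_0)\varepsilon$. Also $|h^c|_1\le C(S_0)\varepsilon e^{-(1+\gamma)z}$.*

*(iii) A solution satisfying (2.16) for $0\le s<S$ extends to a longer slab, on which the quantities in (ii) obey the same bounds with some finite constant. The best constants in (2.16) depend continuously on the length of the slab.*

*(iv) The solution satisfies (2.6) and (1.1).*

*Proof.* Pull the data back by a radial diffeomorphism that is the identity near the origin and equals $r\mapsto r-m(2\log r+1)$ for $r\ge2$. For large $r$, the metric $(1+2m/\langle r\rangle)e$ becomes

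$$\Big(1-\frac{2m}r\Big)dr^2+(r^2-4mr\log r)\,d\omega^2+O(\varepsilon r^{-2}\log^2r).$$

So (2.14) holds for the new data with $C\varepsilon$ in place of $\varepsilon$, and with the metric induced by $g_0$ as the comparison metric.

At $t=0$ set

$$g_{ij}=\mathring g_{ij},\qquad g_{0\mu}=(g_0)_{0\mu},\qquad\partial_tg_{ij}=-2\sqrt{-g_{00}}\,k_{ij},$$

and determine $\partial_tg_{0\mu}$ from (2.6). Since $\partial_tg_0=0$ at $t=0$, (2.9) shows that $(h,\langle r\rangle\partial_th)=O(\varepsilon\langle r\rangle^{-1-\gamma})$, with the corresponding bounds on spatial derivatives. Higher time derivatives are obtained from (2.8) and (2.11). This gives (i). By (2.10) and (2.14), $|w|_N\lesssim\varepsilon$ initially.

On a bounded $s$-interval we have $\xi\sim1$ and $\mathcal E=\mathcal B$. There (2.7) multiplied by $\ell^2$, together with (2.11) divided by $\tau$, is a symmetric hyperbolic system for $(H^e,XH^e,w)$. Its coefficients are uniformly smooth. The derivatives of $H$ in (2.11) are terms of order zero in this system.

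The forcing at the zero solution is $O(\varepsilon)$, by (2.5) and (2.13). The standard theorem gives existence and the Sobolev bounds in (ii). It also gives the extension in (iii), because (2.16) bounds the $C^1$ norm of the unknown.

On bounded $s$-intervals, (2.8) can be read as a linear wave system for $h$ with uniformly regular coefficients. Its data, and its source $\ell^2(2\mathrm{Ric}(g_0)-2T)$, are $O(e^{-(1+\gamma)z})$ in local Sobolev norms. Local energy estimates give the stated bound on $|h^c|_1$. It follows that $\tau^{1-\kappa}\mu^{-1}|h^c|$ and $|H^b|_2+|w|_1$ are uniformly Lipschitz in $s$ on bounded slabs. This proves the continuity in (iii).

For (iv), note that (2.11) is equivalent to $\operatorname{div}_gT=0$. The Bianchi identity then gives a homogeneous linear wave system for $g^{\alpha\beta}\Gamma^\mu_{\alpha\beta}-f^\mu$. Its Cauchy data vanish, by construction and by (1.2); see [4]. So (2.6) holds, and (2.7) is the Einstein equation. ∎

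## Appendix B. Existence of initial data

Let $(\bar E,\bar J)$ be the energy and momentum densities of the reference flow at $t=0$. They are $O(\langle r\rangle^{-8})$, and each derivative gains a power of $\langle r\rangle$.

**Proposition B.1.** *Suppose that $\int\bar J\,dx=0$, as holds for (2.2). For all small $\delta>0$ there are solutions of (1.2) satisfying (2.14) with $\varepsilon=C\delta$.*

*Proof.* We use the conformal method [4]. Solve $\Delta Y+\frac13\nabla\operatorname{div}Y=\delta\bar J$ by convolution, and put

$$\sigma_{ij}=\partial_iY_j+\partial_jY_i-\tfrac23e_{ij}\operatorname{div}Y .$$

Since $\int\bar J=0$, we have $\sigma=O(\delta\langle r\rangle^{-3})$. The contraction principle applied to the Newtonian potential gives a solution of

$$-8\Delta\varphi=2\delta\bar E\varphi^5+|\sigma|^2\varphi^{-7}.$$

The right side is $O(\delta\langle r\rangle^{-6})$. Hence $\varphi=1+m/(2\langle r\rangle)+O(\delta\langle r\rangle^{-2})$ with $m=O(\delta)$, and with the corresponding bounds on derivatives.

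Then $\mathring g=\varphi^4e$ and $k=\varphi^{-2}\sigma$ solve (1.2) with $E=\delta\bar E$ and $J=\delta\varphi^{-6}\bar J$. The map $(\mathring\rho,\mathring v)\mapsto(E,J)$ is a diffeomorphism onto $\{|J|<E\}$, and it is homogeneous in $\mathring\rho$. Inverting it gives fluid data satisfying (2.14). ∎

With strict inequalities, the hypotheses of Theorem 2.3 define an open subset of the solutions of (1.2), in the weighted norm of (2.14) with $m$ as a parameter. The inversion above also shows that *every* sufficiently small smooth perturbation of $(\mathring g,k)$ supported in a given ball is accompanied by fluid data in this set. For the flow (2.2), Theorem 2.3 and Proposition B.1 yield Theorem 1.1.
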